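\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bt}{\mathbf t}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}

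\title{Quiver moduli and the Batyrev--Tschinkel conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Moduli spaces of representations}

Let $K$ be a number field, $A$ a finite dimensional semisimple $K$-algebra, and $I$ a finite dimensional $A$-bimodule on which $K$ acts centrally. Suppose that the tensor algebra $\Lambda=T_A(I)$ is finite dimensional. Let $M$ be a finite dimensional $A$-module, of class $d\in K_0(A)$. The $\Lambda$-module structures on $M$ form the vector space
\[
V=\Hom_A(I\otimes_AM,M),
\]
on which the reductive group
\[
G=\Aut_A(M)/\Gm
\]
acts. When $A=K^n$, this is the space of representations of dimension $d$ of a quiver without oriented cycles. Other algebras $A$ give twisted forms. Fix a character $\theta$ of $G$. Characters, semi-invariants and submodules are defined over $K$ unless otherwise stated.

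\medskip
\noindent{\bf Hypotheses.} (i) Some character of $\Aut_A(M)$ restricts to the identity on $\Gm$.

(ii) The $\theta$-semistable locus $V^{ss}$ is not empty, and all its geometric points are stable.
\medskip

Then $X=V^{ss}/G$ is smooth and projective, and $\pi:V^{ss}\to X$ is a $G$-torsor \cite{King}. We call $X$ a \emph{fine moduli space}, and we assume that $\dim X>0$. Examples are the flag varieties of $GL_n$, the moduli spaces of Kronecker modules with coprime dimensions, and all smooth del Pezzo surfaces of degree $5$.

Let $L$ be a big line bundle on $X$, with an adelic metric and associated height $H_L$. The purpose of this paper is to find the asymptotic number of rational points of bounded height, with its leading constant, for every such $L$.

\subsection{Motivation}

Let $a$ be the least real number such that $aL+K_X$ is pseudo-effective. Let $b$ be the codimension of the smallest face of the pseudo-effective cone containing this class. The conjecture of Batyrev and Manin \cite{FMT,BM} predicts the order of growth $B^a(\log B)^{b-1}$. In its present form it allows the removal of a thin set \cite{Pe2,LST}. For $L=-K_X$ the leading constant was predicted by Peyre \cite{Pe1}.

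For other $L$ the expected picture is different. If $aL+K_X$ is not rigid, the points should concentrate on the fibres of its Iitaka fibration. Batyrev and Tschinkel \cite{BT2} predict that the constant is then an infinite series of Tamagawa numbers, one for each fibre. To prove this one must count points on each fibre, show that the series converges, and show that infinitely many fibres together contribute nothing more.

Asymptotic formulas for arbitrary polarizations are known for flag varieties \cite{FMT,BM}, toric varieties \cite{BT1}, and some other equivariant compactifications, such as those of vector groups \cite{CLT}. The proofs use harmonic analysis on a group acting with a dense orbit. Frei and Loughran \cite{FL} treat conic bundles when $L$ is close enough to the class of a fibre. On quintic del Pezzo surfaces the anticanonical height is studied in \cite{Br,BF,BD,HBL}. Most fine moduli spaces have no dense orbit, and we impose no condition on $L$.

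\subsection{The asymptotic formula}

\subsubsection{The predicted constant}\label{const}

Let $q:X\dashrightarrow Y$ be the Iitaka fibration of $aL+K_X$. Here $Y$ may be a point. Let $X_y$ be a general fibre of a resolution of $q$. There is a unique effective $\Q$-divisor equivalent to $aL+K_{X_y}$. Let $X_y^\circ$ be the complement of its support.

On $X_y^\circ$ we have $-K_{X_y}\sim_\Q aL$, so the metric of $L$ defines a measure $\omega_v$ on each $X_y^\circ(K_v)$. Put $\Pi=\Pic(X^\circ_{y,\overline K})$, and let $\zeta(s,\Pi)=\prod_{v}\zeta_v(s,\Pi)$ be its Artin $L$-function, with $\zeta_v=1$ at the infinite places. Suppose that $\Pic(X_y^\circ)$ has rank $b$. The Tamagawa measure on the adelic points $X_y^\circ(\A)$ is
\[
\mu_y=\lim_{s\to1}(s-1)^b\zeta(s,\Pi)\cdot|\mathrm{disc}\,K|^{-\dim X_y/2}\prod_v\zeta_v(1,\Pi)^{-1}\omega_v .
\]
Let $C_y$ be the dual of the effective cone of $X_y^\circ$, with the Lebesgue measure normalized by the lattice dual to $\Pic(X_y^\circ)$. Put
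\[
c_y=\frac{\mu_y(X_y^\circ(\A))}{a\,(b-1)!}\int_{C_y}e^{-L\cdot\beta}\,d\beta .
\]
We shall see that $H^1(K,\Pi)=0$ and that $X_y$ satisfies weak approximation. Thus $c_y$ is the constant attached to $X_y$ in \cite{BT2}.

\subsubsection{Statement}

\begin{theorem}\label{main}
Let $X$ be a fine moduli space over a number field $K$, and $L$ a big line bundle on $X$ with an adelic metric. There is a thin set $Z\subset X(K)$ with the following properties. Put $\cY=q(X(K)\setminus Z)$.

1 - The series $c=\sum_{y\in\cY}c_y$ converges, and $c>0$.

2 - As $B\to\infty$,
\[
\#\{x\in X(K)\setminus Z:\ H_L(x)\le B\}\ \sim\ c\,B^a(\log B)^{b-1}.
\]
The same statements hold after adding any proper closed subset to $Z$.
\end{theorem}

The set $Z$ is described in \S\ref{thin}. We do not claim that it is minimal, and we give no error term.

\subsubsection{The method}

The idea is to replace the action of $G$ on $V$ by other actions. Up to codimension $2$, each $X_y^\circ$ is the quotient of an open subset of an affine space $W$ by a group $H$, in general not reductive. There are several such presentations. In each of them the count is a lattice point problem with no short side, as long as the heights stay in a certain simplicial cone. These cones subdivide $C_y$.

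Passing between actions of different non-reductive groups with the same orbits is the principle of the quasi-isomorphisms of Dr\'ezet \cite{Dr}. The flags used here to do so are related to the Schur sequences of \cite{DW} and the well covering pairs of \cite{Re}. We find them by minimizing a norm, as in \cite{Ke}. The counting uses averaging over a fundamental domain, a method of Siegel developed by Bhargava \cite{Bh}.

\subsection{Plan of the following chapters}

Chapter 2 describes the presentations in a simple case. In chapter 3 we subdivide the cone of nef curves by means of canonical flags. In chapter 4 we deduce the presentations of the fibres of $q$. Chapter 5 counts points on one fibre. In chapter 6 we prove that almost all points lie on finitely many fibres, and deduce Theorem \ref{main}. Chapter 7 gives applications.

\section{A simple example}

Consider five linear maps $K\to K^2$. Thus $d=(2;1,1,1,1,1)$ and $G=(GL_2\times\Gm^5)/\Gm$. For the symmetric stability condition, $X$ is the split quintic del Pezzo surface.

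Let $L=-K_X+f$, where $f$ is the class of a fibre of the cross-ratio $q$ of the first four vectors. Then $a=b=1$. Every representation has a unique subrepresentation of dimension $(2;1,1,1,1,0)$. Fixing it up to isomorphism amounts to fixing a fibre of $q$. What remains is the fifth vector, so $W=K^2$ and $H=\Gm$. The constant $c$ is a sum of constants of Schanuel type, one for each fibre.

Now let $L=-K_X$. Then $Y$ is a point and $b=5$. A general representation has a unique flag with dimensions
\begin{gather*}
(1;1,0,0,0,0)<(2;1,0,0,0,0)<(2;1,1,0,0,0)\\
<(2;1,1,1,0,0)<(2;1,1,1,1,0).
\end{gather*}
Fixing the graded representation amounts to fixing the first vector. We obtain $W=(K^2)^4$ and $H=(P\times\Gm^4)/\Gm$, where $P$ is a Borel subgroup of $GL_2$. This presentation accounts for the points whose heights lie in the cone spanned by the five classes above. Other flags account for the rest of the nef cone.

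\section{Canonical flags}

\subsection{Notation}\label{notation}

For classes $e,e'$ of $A$-modules put
\[
\langle e,e'\rangle=\dim_K\Hom_A(e,e')-\dim_K\Hom_A(I\otimes_Ae,e').
\]
Decompose $M$ into simple modules, and order the summands in each isotypic component. This gives a maximal split torus $T\subset G$ and a dominant chamber $\ft^+$ in $\ft=X_*(T)\otimes\R$. For $0<e<d$, let $M_e$ be the submodule of class $e$ formed by the first summands. Let $\lambda_e$ be the cocharacter with weight $1$ on $M_e$ and weight $0$ on the other summands.

A \emph{type} is a chain $\sigma=(0<e_1<\dots<e_r<d)$. We also write $\sigma$ for the open cone spanned by the $\lambda_{e_k}$. These cones partition $\ft^+$. Let $P_\sigma$ be the stabilizer of the flag $(M_{e_k})$, and $G_\sigma$ its standard Levi subgroup. Let
\[
V_\sigma=V^0_\sigma\oplus V_\sigma^+
\]
be the space of representations preserving the flag. The cocharacters in $\sigma$ have weight zero on $V^0_\sigma$ and positive weights on $V^+_\sigma$. The component in $V_\sigma^0$ of $x\in V_\sigma$ is its graded representation $x^0$. We have a proper morphism
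\[
p_\sigma:G\times^{P_\sigma}V_\sigma\longrightarrow V .
\]
Its fibre over $x$ is the variety of flags of submodules of $x$ of type $\sigma$. We identify a class $e$ with the type $(0<e<d)$.

\begin{definition}
A type $\sigma$ is \emph{covering} if $p_\sigma$ is surjective. A covering class $e$ is \emph{canonical} if $p_e$ is birational. It is \emph{exceptional} if $p_e$ is generically finite of degree at least $2$. We denote by $\Gamma$ the union of the cones of the covering types all of whose members are canonical.
\end{definition}

A subchain of a covering type is covering, so $\Gamma$ is a fan. If $e$ is covering, the general fibre of $p_e$ has dimension $\langle e,d-e\rangle$ (cf.\ \cite{Sch}). Hence this integer is nonnegative, and it vanishes exactly when $e$ is canonical or exceptional.

Let $\kappa$ be the character $\det V$ and $2\rho$ the sum of the positive roots. For $\lambda=\sum s_k\lambda_{e_k}\in\sigma$ we have
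\begin{equation}\label{psi}
\sum_w\max(0,w(\lambda))-2\rho(\lambda)=\kappa(\lambda)-\sum_ks_k\langle e_k,d-e_k\rangle ,
\end{equation}
where $w$ runs over the weights of $V$. Roots and weights are counted with multiplicities. Indeed both sides are linear on $\overline\sigma$, and they agree on each $\lambda_{e_k}$.

Let $N=K_0(A)_\R/\R d$. This is the dual of the space of real characters of $G$. The natural map $\pr:\ft\to N$ sends $\lambda_e$ to $e$. The weights of the nonzero semi-invariant polynomials on $V$ generate a rational polyhedral cone, by finite generation of invariants. We call it the \emph{weight cone}, and denote its dual by $C\subset N$.

Every covering class $e$ lies in $C$. Indeed a nonzero semi-invariant does not vanish identically on $V_e$, and $\lambda_e(t)x$ has a limit at $t=0$ for $x\in V_e$.

\subsection{The subdivision}

\begin{lemma}\label{jac}
Let $\sigma$ be a cone of $\Gamma$. There is a dense $G_\sigma$-invariant open subset $O\subset V_\sigma^0$ such that $p_\sigma$ is an open immersion on $G\times^{P_\sigma}(O+V_\sigma^+)$. In particular the flag of type $\sigma$ is a regular function of $x\in V$ near every point of $O$.
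\end{lemma}

\begin{proof}
The map $p_\sigma$ is birational, since each member of the flag is generically unique. Its Jacobian at $[1,x]$ is the determinant $J(x)$ of the map $\mathfrak g/\mathfrak p_\sigma\to V/V_\sigma$, $\xi\mapsto\xi x$. The polynomial $J$ is a nonzero semi-invariant of $P_\sigma$. Its weight on $\lambda_{e_k}$ is $\langle e_k,d-e_k\rangle=0$. Therefore $J(x)=J(x^0)$. Take $O=\{J\ne0\}\subset V_\sigma^0$. An \'etale birational morphism is an open immersion.
\end{proof}

\begin{proposition}\label{fan}
The map $\pr:\Gamma\to C$ is bijective.
\end{proposition}

\begin{proof}
We fix a lift of $\beta\in C$ to $K_0(A)_\R$, and lift cocharacters to $\Aut_A(M)$ accordingly.

\emph{Surjectivity.} By Hilbert's irreducibility theorem there is an $x\in V(K)$ whose flags of submodules all have covering type, and which has no submodule of exceptional class. By King's criterion \cite{King} and the rationality of instability \cite{Ke}, a character which is nonnegative on all submodules of $x$ lies in the weight cone. So $\beta$ is a nonnegative combination of classes of submodules of $x$, modulo $d$.

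Consider decreasing real filtrations of $x$ by submodules. Such a filtration has a class $\sum_s s[\gr_s]$ and a squared norm $\sum_ss^2\dim_K\gr_s$. Given two filtrations $x_{\ge s}$ and $x'_{\ge s}$, the submodules $\sum_{u+u'=s}x_{\ge u}\cap x'_{\ge u'}$ form a third. Its class is the sum of their classes, because the two filtrations have a common splitting over $A$. Hence there are filtrations of class $\beta$.

There are finitely many types, so one of these filtrations has least norm. Let $s_1>s_2>\cdots$ be its weights, $\gr_1,\gr_2,\dots$ its graded modules, and $(e_k)$ its type. Suppose that $u:\gr_i\to\gr_j$ is a nonzero homomorphism with $i<j$. Give $\gr_i/\ker u$ the weight $s_i-\epsilon$, and give $\mathrm{im}\,u$ the weight $s_j+\epsilon$. For small $\epsilon>0$ this is a filtration by submodules with the same class and a smaller norm, which is impossible.

Thus $\Hom_\Lambda(\gr_i,\gr_j)=0$ for $i<j$. This space is the kernel of a linear map $\Hom_A(\gr_i,\gr_j)\to\Hom_A(I\otimes_A\gr_i,\gr_j)$, so $\langle\gr_i,\gr_j\rangle\le0$. Summing gives $\langle e_k,d-e_k\rangle\le0$. By the choice of $x$ the type is covering and no $e_k$ is exceptional. So every $e_k$ is canonical, and $\beta\in\pr(\Gamma)$.

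\emph{Injectivity.} Let $\lambda\in\sigma$ and $\lambda'\in\sigma'$ be two points of $\Gamma$ above $\beta$. Fix a member $e$ of $\sigma$ and an isotypic component $M'$ of $M$. Put $m=\dim_K(M_e\cap M')$. Intersecting the unique submodule of class $e$ with $M'$ gives an equivariant rational map from $V$ to the space of lines in $\bigwedge^mM'$. Write it as a polynomial map $\gamma:V\to\bigwedge^mM'$ whose coordinates have no common factor. Then
\[
\gamma(gx)=\chi(g)^{-1}g\,\gamma(x)
\]
for a character $\chi$ of $\Aut_A(M)$, and $\gamma$ is nonzero wherever the rational map is regular.

By Lemma \ref{jac} we can evaluate at a general $x^0\in V_\sigma^0$. This point is fixed by $\lambda$, so $\chi(\beta)$ is the sum of the $m$ largest weights of $\lambda$ on $M'$. Next choose $x\in V_{\sigma'}$ with $\gamma(x)\ne0$. Since $\gamma(\lambda'(t)x)$ stays bounded as $t\to0^+$, some weight of $\lambda'$ on $\bigwedge^mM'$ is at least $\chi(\beta)$.

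Hence the concave polygon of the weights of $\lambda'$ on $M'$ lies above that of $\lambda$ at the vertices of the latter, and therefore everywhere. By symmetry the polygons coincide. As this holds for all $M'$, we have $\lambda=\lambda'$.
\end{proof}

\section{Presentations of the fibres}

\subsection{The face of $L$}

Every line bundle on $X$ comes from a character of $G$, and $\kappa$ gives $-K_X$. The kernel of this correspondence is generated by the weights $\chi_1,\dots,\chi_p$ of the prime divisors of $V$ contained in $V\setminus V^{ss}$. The effective cone of $X$ is the image of the weight cone. In particular $a$ is rational. It is positive because $X$ is unirational.

Represent $L$ by a rational character $\ell$. After adding to $\ell$ a large positive multiple of $\sum\chi_i$, we may assume that
\[
D=a\ell-\kappa
\]
is the sum of $\sum\chi_i$ and an element of the weight cone. Then
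\[
F=\{\beta\in C:\ D(\beta)=0\}
\]
is the cone of nef curve classes of $X$ orthogonal to $aL+K_X$. It has dimension $b$, and $\ell$ is positive on $F\setminus\{0\}$ because $L$ is big.

Since $F$ is a face of $C$, the set $\Gamma_F=\Gamma\cap\pr^{-1}(F)$ is a subfan of $\Gamma$. We call its cones of dimension $b$ the \emph{chambers}. By Proposition \ref{fan} their images subdivide $F$.

Let $\cS$ be the set of nonzero semi-invariants whose weight vanishes on $F$. Their weights span $F^\perp$, and $D$ lies in the relative interior of the cone which they generate. So every element of $\cS$ divides a nonzero semi-invariant whose weight is a multiple of $D$. It follows that the function field of $Y$ is generated by the quotients of two elements of $\cS$ with the same weight. (This field is algebraically closed in $K(X)$, as the next paragraph shows.)

\subsection{The presentation attached to a chamber}\label{pres}

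Let $\sigma$ be a chamber. If $f\in\cS$, then $f(x)=f(x^0)$ for $x\in V_\sigma$. Conversely, a semi-invariant which is not identically zero on $V^0_\sigma$ belongs to $\cS$, because $\pr(\sigma)$ spans $F$. We claim that
\[
K(Y)=K(V_\sigma^0)^{G_\sigma}
\]
as subfields of $K(V_\sigma)^{P_\sigma}=K(X)$. One inclusion follows from the equality $f(x)=f(x^0)$. For the other, write an element of the right hand side as a quotient $f_1/f_2$ of coprime semi-invariants on $V$. By Lemma \ref{jac} it is regular at a general point of $V^0_\sigma$. So $f_2$ is nonzero at that point, and $f_2\in\cS$.

By Rosenlicht's theorem we may shrink $Y$, and the open set $O$ of Lemma \ref{jac}, so that $O\to Y$ is a smooth geometric quotient by $G_\sigma$. We do this for all chambers simultaneously. We shall shrink $Y$ finitely many more times. Let
\[
X_\sigma=(O+V_\sigma^+)^{ss}/P_\sigma .
\]
This is a dense open subset of $X$ on which $q$ is a smooth morphism. Let $y$ be the image of $x^0\in O$. Put
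\[
W=x^0+V_\sigma^+,\qquad W^{ss}=W\cap V^{ss},
\]
and let $H$ be the stabilizer of $W$ in $P_\sigma$. The fibre of $X_\sigma$ over $y$ is
\[
X_{\sigma,y}=W^{ss}/H .
\]

Suppose that $x^0$ is rational. The inverse image of $H$ in $\Aut_A(M)$ is the group of units of a finite dimensional algebra. This algebra consists of the endomorphisms preserving the flag whose graded part commutes with $x^0$. By hypothesis (i) the group of units is isomorphic to $H\times\Gm$. So $H$ is connected, and has trivial $H^1$ over every extension of $K$. The same argument applies to $G$ and to the stabilizer of $x^0$ in $G_\sigma$. In particular the rational points of $O$ above $y$ form one $G_\sigma(K)$-orbit.

By Wedderburn's theorem we have $H=S\ltimes U$, with $U$ unipotent, $S\subset G_\sigma$, and $S\times\Gm$ the group of units of a semisimple algebra. The cocharacters in $\sigma$ are central in $S$ and have nonnegative weights on the Lie algebra of $U$.

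\begin{proposition}\label{fibre}
After shrinking $Y$, there is a thin subset $Z_Y\subset Y(K)$ such that the following hold for every chamber $\sigma$ and every $x^0\in O(K)$ with image $y\notin Z_Y$.

1 - The complement of $W^{ss}$ in $W$ has codimension at least $2$.

2 - $X_{\sigma,y}$ is open in $X_y^\circ$, with complement of codimension at least $2$.

3 - The Galois module $\Pi$ is the group of geometric characters of $H$, and $\Pic(X_y^\circ)$ has rank $b$.

4 - The dual of $\Pic(X_y^\circ)_\R$ is the linear span of $F$, and $C_y=F$.
\end{proposition}

\begin{proof}
1 - The equations of the divisors in $V\setminus V^{ss}$ belong to $\cS$. Remove their zeros from $O$. The unstable locus then has codimension at least $2$ in $O+V^+_\sigma$, and hence in the general fibre over $O$.

It follows that the geometric Picard group of $X_{\sigma,y}$ is the group of geometric characters of $H$. It also follows that every regular function on $X_{\sigma,y}$ is constant, since a cocharacter of $H$ contracts $W$ to a point.

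A prime divisor of $X$, with equation $f$, misses the generic fibre of $X_\sigma$ if and only if $f\in\cS$. Indeed, if $f\in\cS$, its zeros in $O$ form a proper invariant closed subset. Conversely, if $f$ has no zero on a general $W^{ss}$, then it has none on $W$, and so $f(x^0)\ne0$.

2 - Choose a resolution $\widetilde X\to X$ of $q$ which is an isomorphism over all the $X_\sigma$. A prime divisor of $\widetilde X\setminus X_\sigma$ is either exceptional, with positive discrepancy, or comes from an element of $\cS$. Choose $f_0\in\cS$, of weight a multiple of $D$, divisible by these finitely many elements. It defines an effective $\Q$-divisor equivalent to $aL+K_{\widetilde X}$ whose support contains all the divisors of $\widetilde X\setminus X_\sigma$. After removing the zeros of $f_0$ from $O$, this support does not meet $X_{\sigma,y}$. Its restriction to $X_y$ is the only effective $\Q$-divisor in its class, because $X_{\sigma,y}$ has only constant functions. This proves 2 for general $y$.

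3 - The first assertion follows from the above. The Picard group of the generic fibre of $X_\sigma$ is the quotient of $\Pic X$ by the weights of $\cS$. So it has rank $b$. After shrinking $Y$, the groups $\Pi$ form a local system with finite monodromy. By Hilbert's irreducibility theorem, for $y$ outside a thin set $Z_Y$ the Galois group of $K$ has the same image as that of $K(Y)$. For these $y$ the rank is $b$.

4 - Finitely many elements of $\cS$ have weights spanning $F^\perp$, and we may assume that they have no zeros in $O$. So $F^\perp$ restricts to zero on $H$. On the other hand $H$ contains the $b$ cocharacters $\lambda_e$, $e\in\sigma$, whose images span $F$. With 3, this identifies the dual of $\Pic(X_y^\circ)_\R$ with the span of $F$.

A semi-invariant of $H$ on $W$ has nonnegative weight on $\sigma$. So $C_y$ contains $\pr(\sigma)$ for every chamber, and hence contains $F$. Conversely, for general $y$, finitely many generators of the effective cone of $X$ restrict to effective divisors of $X_y^\circ$. Hence $C_y\subset F$.
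\end{proof}

\noindent{\bf Remark.} The module $\Pi\oplus\Z$ is a permutation module, so $H^1(K,\Pi)=0$. Every local point of $X_{\sigma,y}$ lifts to $W^{ss}$, so $X_y$ satisfies weak approximation. This proves the assertions of \S\ref{const}.

\subsection{The thin set}\label{thin}

Choose any dense open subset $X'\subset X$, contained in all the $X_\sigma$, with the following two properties. No point of $\pi^{-1}(X')$ has a flag of non-covering type. The generically finite maps $p_e$ are finite over $\pi^{-1}(X')$. Let $Z$ be the set of $x\in X(K)$ satisfying one of the following conditions:
\begin{enumerate}
\item $x\notin X'$;
\item the module $x$ has a submodule of exceptional class, defined over $K$;
\item $x\in X'$ and $q(x)\in Z_Y$.
\end{enumerate}
This set is thin. For (2) use the covers $(V_e\cap V^{ss})/P_e\to X$. For (3) use the fact that the generic fibre of $q$ is geometrically integral. The inverse image of $Z$ in $V(K)$, which we also denote by $Z$, is thin as well. So $\cY$ is not empty.

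For each $y\in\cY$ and each chamber $\sigma$ we fix $x^0\in O(K)$ above $y$. It exists because the unique flag of a rational point of $X_\sigma$ is rational. This fixes $W$ and $H$.

The set $Z\cap W(K)$ is thin in $W$. Indeed, let $e$ be exceptional. The proper map $p_e$ is generically finite over $W$. If it had a rational section over $W$, every point of $W(K)$ would lift, by the Lang--Nishimura lemma. This would contradict $y\in\cY$.

\section{Counting on one fibre}

Fix $y\in\cY$ and a chamber $\sigma=(e_1<\dots<e_b)$. For $\delta>0$ put
\[
\sigma_\delta=\Big\{\sum s_k\lambda_{e_k}\in\overline\sigma:\ s_k\ge\delta\sum_js_j\text{ for all }k\Big\}.
\]
For $\lambda\in\ft$, let $\bt(\lambda)\in T(\A)$ be $\exp(-\lambda/[K:\Q])$ at every infinite place and $1$ at the finite places. Thus $|\chi(\bt(\lambda))|=e^{-\chi(\lambda)}$ for each character $\chi$ of $T$. Adelic affine spaces and groups carry their Tamagawa measures.

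\subsection{Lattice points}

\begin{lemma}\label{riemann}
Let $\Psi$ be a continuous function with compact support on $W^{ss}(\A)$. Let $g$ stay in a compact subset of $H(\A)$ on which all characters have absolute value $1$. Let $\lambda$ tend to infinity in the span of $\sigma$, within a bounded distance of $\sigma_\delta$. Then, uniformly in $g$,
\[
\big|\det{}_{V^+_\sigma}\bt(\lambda)\big|\sum_{w\in W^{ss}(K)\setminus Z}\Psi(\bt(\lambda)gw)\longrightarrow\int\Psi(w)\,dw .
\]
\end{lemma}

\begin{proof}
The elements $g'=\bt(\lambda)g\,\bt(\lambda)^{-1}$ stay in a compact set and preserve $dw$. The functions $\Psi(g'\,\cdot)$ are equicontinuous and supported in one compact set. So we may assume that $g=1$. By uniform approximation we may also assume that $\Psi=\prod\Psi_v$, with $\Psi_v$ locally constant at the finite places and equal to the characteristic function of $W^{ss}(\cO_v)$ for almost all $v$.

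Take $x^0$ as the origin of $W$. First ignore $Z$, and replace $W^{ss}(\cO_v)$ by $W(\cO_v)$ at the places of residue characteristic greater than some large $R$. We then count points of finitely many cosets of a lattice, in a box all of whose sides tend to infinity. The sum is a Riemann sum, and tends to the corresponding integral. By Proposition \ref{fibre}, 1, these integrals tend to $\int\Psi$ as $R\to\infty$.

The error made is controlled by the sieve of Ekedahl, in the form of \cite[Lemma 5.1]{Po}: for two coprime polynomials over $\Z$, the upper density of the points at which they have a common prime factor greater than $R$ tends to $0$ as $R\to\infty$. The density is taken over boxes with all sides tending to infinity. We apply this, in a $\Z$-basis adapted to the weights, to the norms of two coprime polynomials vanishing on $W\setminus W^{ss}$.

Finally $Z\cap W(K)$ is thin. So it is a finite union of sets each of which misses a fixed positive proportion of the residue classes modulo infinitely many primes \cite[\S3.6]{Se}. Imposing a large finite number of these congruences shows that it has density zero in our boxes.
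\end{proof}

\subsection{The contribution of a chamber}

For a compact subset $\cK\subset W^{ss}(\A)$ put
\[
E(y,\sigma,\cK,\delta)=\{\pi(w):\ w\in W^{ss}(K)\setminus Z,\ \ \bt(\lambda)w\in\cK\text{ for some }\lambda\in\sigma_\delta\}.
\]
For $E\subset X(K)$, denote by $\underline n(E)$ and $\overline n(E)$ the lower and upper limits, as $B\to\infty$, of
\[
\frac{\#\{x\in E:\ H_L(x)\le B\}}{B^a(\log B)^{b-1}} .
\]
Transport the measure $d\beta$ of \S\ref{const} to the span of $\sigma$, and put
\[
c_{y,\sigma}=\frac{\mu_y(X_y^\circ(\A))}{a\,(b-1)!}\int_\sigma e^{-\ell(\lambda)}d\lambda\ \in\ (0,+\infty].
\]
By Propositions \ref{fan} and \ref{fibre} we have $\sum_\sigma c_{y,\sigma}=c_y$.

\begin{proposition}\label{onefibre}
We have
\[
\sup_{\cK,\delta}\ \underline n(E(y,\sigma,\cK,\delta))=\sup_{\cK,\delta}\ \overline n(E(y,\sigma,\cK,\delta))=c_{y,\sigma}.
\]
\end{proposition}

\begin{proof}
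The proof has three steps.

\medskip
\noindent{\bf Step 1 -} \emph{The measures.}
The group $H(\A)$ acts freely and properly on $W^{ss}(\A)$. The quotient is $X_{\sigma,y}(\A)$, by the triviality of $H^1$ and Lang's theorem. This quotient has full measure in $X_y^\circ(\A)$, by Proposition \ref{fibre}, 2.

Constant volume forms on $W$ and on the Lie algebra of $H$ trivialize the pull-back of the canonical bundle of $X_{\sigma,y}$. The metric therefore gives a continuous function $h>0$ on $W^{ss}(\A)$ such that
\[
h(gw)=\frac{|\det_{V_\sigma^+}g|}{|\det\Ad_H g|}\,h(w),\qquad h(w)=H_L(\pi(w))^a\ \text{ if }w\in W^{ss}(K).
\]
By \eqref{psi}, $h(\bt(\lambda)w)=e^{-\kappa(\lambda)}h(w)$ for $\lambda$ in the span of $\sigma$. On this span $\kappa=a\ell$.

Let $dg$ be the right invariant Tamagawa measure on $H(\A)$. Let $\Psi\ge0$ be continuous with compact support on $W^{ss}(\A)$, and put $\varphi(\pi(w))=\int\Psi(gw)\,dg$. Every continuous $\varphi\ge0$ with compact support on $X_{\sigma,y}(\A)$ is obtained in this way. Integration along the fibres gives
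\begin{equation}\label{fubini}
\int\frac{\Psi(w)}{h(w)}\,dw=\int\varphi\,d\mu_y .
\end{equation}
Indeed, at each place this is the definition of $\omega_v$. Globally, the normalizing factors of $dg$ and of $\mu_y$ are inverse to each other, since the geometric character group of $H$ is $\Pi$.

Let $S(\A)^1$ be the subgroup of $S(\A)$ on which all characters have absolute value $1$. By Proposition \ref{fibre}, every $g\in H(\A)$ is uniquely a product $\bt(\lambda)su$, with $\lambda$ in the span of $\sigma$, $s\in S(\A)^1$ and $u\in U(\A)$. We have
\[
dg=|\det\Ad_H\bt(\lambda)|\,d\lambda\,ds\,du .
\]
The space $U(\A)/U(K)$ is compact of volume $1$. The space $S(\A)^1/S(K)$ has volume $1$, because the group of units of a semisimple algebra has Tamagawa number $1$ \cite{We}.

\medskip
\noindent{\bf Step 2 -} \emph{Unfolding.}
Since $X_{\sigma,y}(K)=W^{ss}(K)/H(K)$, we have
\[
\sum_{\substack{x\in X_{\sigma,y}(K)\setminus Z\\ H_L(x)\le B}}\varphi(x)=\int_{H(\A)/H(K)}\ \sum_{\substack{w\in W^{ss}(K)\setminus Z\\ h(w)\le B^a}}\Psi(gw)\,dg .
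\]
Let $\Sigma$ be $\sigma_\delta$, or the set of points of its span within a fixed distance of $\sigma_\delta$. Let $\Omega$ be a compact subset of $S(\A)^1/S(K)$. Denote by $J(B)$ the part of the integral where $\lambda\in\Sigma$ and $s\in\Omega$.

The condition $h(w)\le B^a$ reads $h(gw)\le B^ae^{-a\ell(\lambda)}$. Bound its characteristic function above and below by continuous functions, at the cost of multiplying $B$ by $1\pm\epsilon$. Lemma \ref{riemann} applies uniformly to the resulting equicontinuous family. Bounded values of $\lambda$ contribute $O(1)$. Moreover, as $t\to\infty$,
\[
\int_{\lambda\in\Sigma,\ \ell(\lambda)\le t}e^{a\ell(\lambda)}d\lambda\ \sim\ \frac{e^{at}t^{b-1}}{a\,(b-1)!}\int_{\sigma_\delta}e^{-\ell(\lambda)}d\lambda .
\]
Take $t=\log B-a^{-1}\log h$, use \eqref{fubini}, and let $\epsilon\to0$. We obtain
\begin{equation}\label{limit}
\lim_{B\to\infty}\frac{J(B)}{B^a(\log B)^{b-1}}=\frac{\vol(\Omega)}{a\,(b-1)!}\int\varphi\,d\mu_y\int_{\sigma_\delta}e^{-\ell(\lambda)}d\lambda .
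\end{equation}
The supremum of the right hand side, over all $\Omega$, $\delta$ and $0\le\varphi\le1$, is $c_{y,\sigma}$.

\medskip
\noindent{\bf Step 3 -} \emph{Comparison.}
Given $\cK$ and $\delta$, choose $\varphi\le1$ equal to $1$ on $\pi(\cK)$. By properness there is a compact set $\Omega'\subset H(\A)$ such that $\bt(\lambda)w\in\cK$ and $\Psi(gw)\ne0$ imply $g\in\Omega'\bt(\lambda)$. So, if $\Sigma$ and $\Omega$ are large enough, $J(B)$ counts with weight $1$ every point of $E(y,\sigma,\cK,\delta)$ of height at most $B$. Hence $\overline n\le c_{y,\sigma}$.

Conversely, take any $\Omega$, $\delta$ and $\varphi\le1$, with $\Sigma=\sigma_\delta$. Then $J(B)$ counts each point with weight at most $1$. A point with nonzero weight has a representative $w$ such that $\Psi(\bt(\lambda)suw)\ne0$, where $\lambda\in\sigma_\delta$ and $su$ lies in a fixed compact set. The conjugates $\bt(\lambda)su\,\bt(\lambda)^{-1}$ are bounded. So $\bt(\lambda)w$ lies in a fixed compact set $\cK$, and $\underline n(E(y,\sigma,\cK,\delta))$ is at least the limit \eqref{limit}.
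\end{proof}

\section{Summation over the fibres}

\subsection{Concentration}

We use the reduction theory of $G$ \cite{Go} in the following form. There is a compact set $\Omega\subset G(\A)$ such that the images of the sets $\Omega\,\bt(\lambda)$, for $\lambda\in\ft^+\cap X_*(T)$, cover $G(\A)/G(K)$. The image of $\Omega\,\bt(\lambda)$ has volume $O(e^{-2\rho(\lambda)})$.

\begin{proposition}\label{conc}
1 - We have $\overline n(X(K)\setminus Z)<\infty$.

2 - For every $\epsilon>0$ there are finitely many sets $E(y,\sigma,\cK,\delta)$ such that the complement $E'$ of their union in $X(K)\setminus Z$ satisfies $\overline n(E')\le\epsilon$.
\end{proposition}

\begin{proof}
Since $X(\A)=V^{ss}(\A)/G(\A)$ is compact, there is a compact set $\cK_0\subset V^{ss}(\A)$ such that $\{g:gx\in\cK_0\}$ has volume at least $1$ for every $x\in V^{ss}(\A)$. Put $\cK_1=\Omega^{-1}\cK_0$ and
\[
V(\lambda)=\{x\in V^{ss}(K)\setminus Z:\ \bt(\lambda)x\in\cK_1\}.
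\]
Unfolding over $G(\A)/G(K)$ gives, for every subset $E\subset X(K)\setminus Z$,
\begin{equation}\label{siegel}
\#E\ \ll\sum_{\lambda\in\ft^+\cap X_*(T)}e^{-2\rho(\lambda)}\,\#\{x\in V(\lambda):\ \pi(x)\in E\}.
\end{equation}

The height attached to a character $\chi$ is the restriction of a continuous positive function on $V^{ss}(\A)$ which transforms by $|\chi|$. So the logarithm of this height is $\chi(\lambda)+O(1)$ on $V(\lambda)$. In particular
\begin{equation}\label{height}
\log H_L(\pi(x))=\ell(\lambda)+O(1)\qquad\text{for }x\in V(\lambda).
\end{equation}

The points of $V(\lambda)$ lie in a fixed lattice. Their components of weight $w$ lie in a ball of radius $O(e^{w(\lambda)/[K:\Q]})$. Write $\lambda=\sum s_k\lambda_{e_k}$, and put
\[
\eta(e)=D(e)+\langle e,d-e\rangle .
\]
Counting lattice points and using \eqref{psi}, we get
\begin{equation}\label{box}
e^{-2\rho(\lambda)}\#V(\lambda)\ \ll\ \exp\Big(a\ell(\lambda)-\sum_ks_k\eta(e_k)\Big).
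\end{equation}

Suppose that $V(\lambda)$ contains a point $x$. The components of $x$ in $\Hom_A(I\otimes_AM_{e_k},M/M_{e_k})$ have weight at most $-s_k$. They vanish as soon as $s_k$ exceeds a constant $s_0$. So the $M_{e_k}$ with $s_k>s_0$ form a flag of submodules of $x$. Since $x\notin Z$, its type is covering and has no exceptional member.

For a member $e$ of this flag both terms of $\eta(e)$ are nonnegative. We have $\eta(e)=0$ exactly when $e$ is canonical and lies in $F$. Let $\lambda'$ be the sum of the terms $s_k\lambda_{e_k}$ with $s_k>s_0$ and $\eta(e_k)=0$, and put $\nu=\lambda-\lambda'$. Then $\lambda'\in\Gamma_F$, and every point of $V(\lambda)$ preserves the flag of $\lambda'$. There are finitely many classes $e$. So \eqref{box} gives, for a constant $\eta_0>0$,
\[
e^{-2\rho(\lambda)}\#V(\lambda)\ \ll\ e^{a\ell(\lambda'+\nu)}e^{-\eta_0|\nu|}.
\]

Fix $\nu$, and sum over the lattice points $\lambda'\in\Gamma_F$ allowed by \eqref{height} and by the condition $H_L\le B$. The fan $\Gamma_F$ has dimension $b$, and $\ell$ is positive on it away from $0$. So the sum is
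\[
O\big(e^{-\eta_0|\nu|}B^a(\log B+|\nu|)^{b-1}\big).
\]
This is summable over $\nu$, which proves 1.

For 2, first choose $R$ so that the terms with $|\nu|>R$ contribute at most $\epsilon/2$ to the upper limit. Then choose $\delta$ so that the terms with $|\nu|\le R$ and with $\lambda'$ outside all the $\sigma_\delta$ contribute at most $\epsilon/2$. This is possible because the slices $\{\ell=1\}$ of the cones $\overline\sigma\setminus\sigma_\delta$ have volume $O(\delta)$.

In each remaining term, $\lambda'\in\sigma_\delta$ for a chamber $\sigma$. Discarding the finitely many terms with $\lambda'=0$, we have $x\in V_\sigma(K)$. Moreover $\bt(\lambda')x$ lies in a compact set $\cK_2\subset V^{ss}(\A)$ depending only on $R$. Now $\bt(\lambda')$ fixes $x^0$. So the rational point $x^0$ lies in a fixed compact subset of $V_\sigma^0(\A)$, and hence in a fixed finite set.

Since $\pi(x)\in X_\sigma$, the flag of type $\sigma$ of $x$ is unique, and $x^0\in O$. Its image $y$ belongs to $\cY$. An element of $G_\sigma(K)$, taken from a finite set, moves $x^0$ to the representative chosen in \S\ref{thin}. This element commutes with $\bt(\lambda')$. Finally $W^{ss}(\A)$ is closed in $V^{ss}(\A)$. Hence $\pi(x)$ belongs to one of finitely many sets $E(y,\sigma,\cK,\delta)$. Applying \eqref{siegel} to the points of height at most $B$ outside these sets gives 2.
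\end{proof}

\subsection{Proof of Theorem \ref{main}}

Sets $E(y,\sigma,\cK,\delta)$ with different values of $y$ are disjoint. Consider two of them with different chambers $\sigma$ and $\sigma'$. As in \eqref{height}, the vector of logarithmic heights of a common point lies within a bounded distance of both $\pr(\sigma_\delta)$ and $\pr(\sigma'_{\delta'})$. By Proposition \ref{fan} these closed cones meet only at $0$. So the two sets have finite intersection, by Northcott's theorem.

Proposition \ref{onefibre}, applied to finite families of pairs $(y,\sigma)$, now gives
\[
\underline n(X(K)\setminus Z)\ \ge\ \sum_{y\in\cY}\sum_\sigma c_{y,\sigma}\ =\ c .
\]
By Proposition \ref{conc}, 1, the series converges. Its sum is positive because $\cY$ is not empty.

In Proposition \ref{conc}, 2, we can merge the sets belonging to the same pair $(y,\sigma)$, by enlarging $\cK$ and decreasing $\delta$. Then Proposition \ref{onefibre} gives
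\[
\overline n(X(K)\setminus Z)\ \le\ c+\epsilon
\]
for every $\epsilon>0$. This proves the asymptotic formula. The last assertion of the theorem holds because the open set $X'$ of \S\ref{thin} can be taken arbitrarily small. \qed

\section{Applications}

\subsection{Quintic del Pezzo surfaces}

\begin{corollary}
Let $X$ be a smooth del Pezzo surface of degree $5$ over a number field, and $L$ a big line bundle with an adelic metric. Then the formula of Theorem \ref{main} holds for the rational points of every sufficiently small dense open subset of $X$.
\end{corollary}

\begin{proof}
The surface is the twist of the quotient of $(\PP^1)^5$ by $PGL_2$ associated with an \'etale $K$-algebra $K'$ of degree $5$ \cite[\S3.1]{Sk}. It is therefore the moduli space for
\[
A=K\times K',\qquad M=K^2\oplus K',\qquad V=\Hom_K(K',K^2).
\]
The character $N_{K'/K}\cdot\det^{-2}$ satisfies hypothesis (i).

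Over $\overline K$, a submodule of given class is determined by a subspace of the plane containing certain of the five lines. If there are finitely many such subspaces, there is at most one. So no class is exceptional. Moreover $Y$ is a point or the fibres of $q$ are conics. In both cases we can take $Z_Y=\emptyset$. Thus $X(K)\setminus Z=X'(K)$.
\end{proof}

More generally, take $M=K^m\oplus K'$, where $K'$ is \'etale of degree greater than $m+1$ and prime to $m$. Theorem \ref{main} then applies to the corresponding twisted moduli space of configurations of points in $\PP^{m-1}$.

\subsection{Singular moduli spaces}

Suppose that $A=K^n$ and that $d$ is indivisible. Let $\theta_0$ be any character for which stable representations exist, and let $X_0$ be the moduli space of $\theta_0$-semistable representations. It may be singular. For a general $\theta$ close to $\theta_0$ there is a birational morphism $X\to X_0$, and an ample line bundle on $X_0$ pulls back to a big line bundle on $X$. So, if $\dim X_0>0$, Theorem \ref{main} gives the asymptotic formula for every polarization of $X_0$.

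\subsection{An example where the thin set is needed}

Consider Kronecker modules $K^3\otimes K^3\to K^2$, with three arrows and $d=(3,2)$. The moduli space $X$ is a Fano variety of dimension $6$ and Picard number $1$. Take $L=-K_X$.

The class $e=(1,1)$ is exceptional. Indeed a general $2\times3$ matrix of linear forms on $\PP^2$ has rank one at exactly three points.

Let $x'$ and $x''$ be general modules over $K$ of dimensions $(1,1)$ and $(2,1)$. Then $\Ext^1(x'',x')$ has dimension $3$. A non-split extension is stable, since a destabilizing submodule would map isomorphically onto $x''$. We obtain a morphism $\PP^2\to X$. The pull-back of $L$ has degree
\[
\kappa(e)=\langle e,d-e\rangle-\langle d-e,e\rangle=3 .
\]
So the morphism is finite. By Schanuel's theorem, the image of $\PP^2(K)$ contains $\gg B$ points of height at most $B$, and they all lie in $Z$. These planes are Zariski dense in $X$. Hence the formula of Theorem \ref{main}, with its constant $c$, holds on no open subset of $X$.

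\begin{thebibliography}{HBL}

\bibitem[BM]{BM} V. Batyrev, Yu. Manin, \emph{Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. 286 (1990).

\bibitem[BT1]{BT1} V. Batyrev, Yu. Tschinkel, \emph{Height zeta functions of toric varieties}, J. Math. Sci. 82 (1996).

\bibitem[BT2]{BT2} V. Batyrev, Yu. Tschinkel, \emph{Tamagawa numbers of polarized algebraic varieties}, Ast\'erisque 251 (1998).

\bibitem[BD]{BD} C. Bernert, U. Derenthal, \emph{Points of bounded height on quintic del Pezzo surfaces over number fields}, preprint (2024).

\bibitem[Bh]{Bh} M. Bhargava, \emph{The density of discriminants of quartic rings and fields}, Ann. of Math. 162 (2005).

\bibitem[Br]{Br} R. de la Bret\`eche, \emph{Nombre de points de hauteur born\'ee sur les surfaces de del Pezzo de degr\'e 5}, Duke Math. J. 113 (2002).

\bibitem[BF]{BF} R. de la Bret\`eche, \'E. Fouvry, \emph{L'\'eclat\'e du plan projectif en quatre points dont deux conjugu\'es}, J. reine angew. Math. 576 (2004).

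\bibitem[CLT]{CLT} A. Chambert-Loir, Yu. Tschinkel, \emph{On the distribution of points of bounded height on equivariant compactifications of vector groups}, Invent. Math. 148 (2002).

\bibitem[DW]{DW} H. Derksen, J. Weyman, \emph{The combinatorics of quiver representations}, Ann. Inst. Fourier 61 (2011).

\bibitem[Dr]{Dr} J.-M. Dr\'ezet, \emph{Espaces abstraits de morphismes et mutations}, arXiv preprint (1999).

\bibitem[FMT]{FMT} J. Franke, Yu. Manin, Yu. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. 95 (1989).

\bibitem[FL]{FL} C. Frei, D. Loughran, \emph{Rational points and non-anticanonical height functions}, Proc. Amer. Math. Soc. 147 (2019).

\bibitem[Go]{Go} R. Godement, \emph{Domaines fondamentaux des groupes arithm\'etiques}, S\'eminaire Bourbaki, expos\'e 257 (1962/63).

\bibitem[HBL]{HBL} D. R. Heath-Brown, D. Loughran, \emph{Manin's conjecture for quintic del Pezzo surfaces with a conic bundle structure}, preprint (2025).

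\bibitem[Ke]{Ke} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem[Ki]{King} A. King, \emph{Moduli of representations of finite dimensional algebras}, Quart. J. Math. 45 (1994).

\bibitem[LST]{LST} B. Lehmann, A. K. Sengupta, S. Tanimoto, \emph{Geometric consistency of Manin's conjecture}, Compos. Math. 158 (2022).

\bibitem[Pe1]{Pe1} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. 79 (1995).

\bibitem[Pe2]{Pe2} E. Peyre, \emph{Points de hauteur born\'ee, topologie ad\'elique et mesures de Tamagawa}, J. Th\'eor. Nombres Bordeaux 15 (2003).

\bibitem[Po]{Po} B. Poonen, \emph{Squarefree values of multivariable polynomials}, Duke Math. J. 118 (2003).

\bibitem[Re]{Re} N. Ressayre, \emph{Geometric invariant theory and the generalized eigenvalue problem}, Invent. Math. 180 (2010).

\bibitem[Sch]{Sch} A. Schofield, \emph{General representations of quivers}, Proc. London Math. Soc. 65 (1992).

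\bibitem[Se]{Se} J.-P. Serre, \emph{Topics in Galois theory}, Jones and Bartlett (1992).

\bibitem[Sk]{Sk} A. Skorobogatov, \emph{Torsors and rational points}, Cambridge University Press (2001).

\bibitem[We]{We} A. Weil, \emph{Adeles and algebraic groups}, Birkh\"auser (1982).

\end{thebibliography}
\end{document}
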